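# Internal waves in polygonal aquariums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spectral type of the internal wave operator in every simple polygon, convex or not, that has a slanted side. There is no singular continuous spectrum, and the absolutely continuous part is Lebesgue of infinite multiplicity on all of $[0,1]$. Nothing is assumed about the ray dynamics. We prove that it is Morse–Smale outside a null set of frequencies satisfying an entropy bound, and we bound the spectral measure on that set. Both estimates come from a Schwarz–Christoffel description of the doubled aquarium at complex frequency.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be the interior of a simple closed polygon. The stream function of a uniformly stratified fluid in $\Omega$, driven at frequency $\lambda\in(0,1)$ with profile $f\in C_c^\infty(\Omega;\mathbb R)$, solves
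$$(\partial_t^2\Delta+\partial_{x_2}^2)u=f(x)\cos\lambda t,\qquad u|_{t=0}=\partial_tu|_{t=0}=0,\qquad u|_{\partial\Omega}=0.\tag{1.1}$$
Equivalently, $(\partial_t^2+P)\Delta u=f\cos\lambda t$, where
$$P:=\partial_{x_2}^2\Delta_\Omega^{-1}$$
and $\Delta_\Omega$ is the Dirichlet Laplacian. On $H^{-1}(\Omega)$ with the norm $\|\nabla\Delta_\Omega^{-1}\cdot\|_{L^2}$, the operator $P$ is self-adjoint with spectrum $[0,1]$; see [Ra]. We write $\mu_f$ for the spectral measure of $f$.

The associated classical objects are the *rays*. Put $\tau=\lambda/\sqrt{1-\lambda^2}$. A ray follows the level lines of $x_1+\tau x_2$ and $-x_1+\tau x_2$ alternately, switching at the boundary. A *band* is a continuous family of closed rays.

Dyatlov–Wang–Zworski [DWZ], for smooth domains, and Li [Li], for domains with up to four corners, analyzed $P$ near frequencies at which the rays are assumed to be Morse–Smale. This leaves open how often the assumption holds, and what the spectrum is when it fails. We answer both questions for polygons. Call a side *slanted* if it is neither horizontal nor vertical.

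**Theorem 1.** *Let $\Omega$ be a simple polygon with at least one slanted side.*

1. *$P$ has no singular continuous spectrum.*
2. *The absolutely continuous part of $P$ is unitarily equivalent to multiplication by $z$ on $L^2([0,1],dz;\ell^2)$.*
3. *For all but finitely many $\lambda$, the number $\lambda^2$ is an eigenvalue if and only if there is a band at frequency $\lambda$. Its multiplicity is then infinite.*

In particular, every free wave $e^{it\sqrt P}w$ is a superposition of standing waves plus a wave that tends weakly to zero. For forced waves, define the energy $\mathcal E(t)=\|\nabla\partial_tu\|_{L^2}^2+\|\partial_{x_2}u\|_{L^2}^2$.

**Theorem 2.** *Let $\Omega$ be as in Theorem 1, and let $u$ solve (1.1).*

1. *For every $f$ and almost every $\lambda$, the ratio $\mathcal E(t)/t$ has a finite limit. For a dense set of $f$, this limit is positive for almost every $\lambda\in(0,1)$.*
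2. *Suppose that all sides are slanted and that their slopes have distinct absolute values. Then $P$ has at most finitely many eigenvalues, and $\mathcal E(t)=O(t\log t)$ locally uniformly in $\lambda$ outside a finite set.*

### 1.1. Dynamical result

**Definition 1.1.** The frequency $\lambda$ is *Morse–Smale* if:

1. no side is parallel to a ray, and no ray joins two corners in finitely many reflections;
2. there are finitely many closed rays, and each has return derivative different from $1$;
3. every other half-ray hits a corner, converges to a corner, or spirals onto a closed ray.

**Theorem 3.** *Let $\Omega$ be as in Theorem 1. There are a finite set $\Lambda$ and an open set $\mathcal G$ of Morse–Smale frequencies such that, for every compact interval $J\subset(0,1)\setminus\Lambda$,*
$$\int_J\log^+\frac1{\operatorname{dist}(\lambda,J\setminus\mathcal G)}\,d\lambda<\infty.\tag{1.2}$$
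*In particular, almost every frequency is Morse–Smale.*

**Remarks.** 1. The slanted side is needed. Without one every return derivative equals $1$, and for a rectangle the spectrum is pure point.

2. A null set can carry singular spectrum, so the last sentence of Theorem 3 does not suffice for Theorem 1. We show that, apart from the contribution of bands, $\mu_f$ gives mass $O(\epsilon\log\frac1\epsilon)$ to intervals of length $\epsilon$. Condition (1.2) compensates for exactly this logarithm.

3. If $\Omega$ is $\lambda$-simple in the sense of [Li], Definition 1.1 implies the hypothesis of that paper. Its description of the limiting profile therefore holds at almost every such $\lambda$. We do not treat curved or multiply connected domains.

### 1.2. Related works

Wave attractors were predicted by Maas–Lam [ML] and observed in [MBSL]. Colin de Verdière–Saint-Raymond [CS] began their microlocal study. The results of [DWZ], [Li] and, with viscosity, Jézéquel–Wang [JW] are local in frequency and assume Morse–Smale dynamics. Colin de Verdière–Li [CL] treat Diophantine rotation numbers, ellipses and rectangles. Troitskaya [Tr] found intervals of continuous spectrum in domains with edges. Singular continuous spectrum does occur in some domains, as shown by Fokin [Fo]; see also the computations in [CHX].

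The closest dynamical result is that of Lenci–Bonanno–Cristadoro [LBC], who prove that attractors occur for almost all parameters in right trapezoids. There the rays are governed by a circle map, which is not the case in a general polygon. Related results on dilation surfaces include [Gh], [HW], [Ta] and [BGT]. A polygon differs from a fixed dilation surface in that its dilation factors change with the frequency.

Several ideas below are borrowed. The induction by degeneration in §4 follows the scheme of Masur [Ma] and Boulanger–Ghazouani–Tahar [BGT], and Lemma 4.1 is a version of Tahar's lemma on pencils [Ta]. Affine structures with complex cone exponents were studied by Veech [Ve]. Complexifying a parameter to obtain a Riemann surface is Arnold's construction of complex rotation numbers; see [BG]. The integration over a parabolic region in §5 comes from Korenblum's theory [Ko].

### 1.3. Organization of the paper

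In §2 we turn the rays into a foliation of a sphere. In §3 we give the sphere a complex structure depending on a complex frequency, and estimate its long annuli. In §4 we show that at every small scale there is either a definite interval of Morse–Smale frequencies or a band. In §5 a harmonic function shows that bands are rare, which proves Theorem 3. Theorems 1 and 2 are proved in §6 and §7.

## 2. Dynamical setup

### 2.1. Polygonal spheres

A *polygonal sphere* $S$ is an oriented simplicial sphere whose triangles are identified, respecting orientation, with triangles in $\mathbb R^2_x$. The gluings along edges are affine, but need not preserve lengths or directions. Lengths and the area $dx$ are computed in the triangles. Let $V$ be the set of vertices.

An edge is *characteristic* for $\tau\in\mathbb R$ if $x_1+\tau x_2$ is constant on it in one of its triangles. If there is no such edge, the level lines of $x_1+\tau x_2$ form a foliation $\mathcal F_\tau$ of $S\setminus V$, tangent to $X_\tau=\partial_{x_2}-\tau\partial_{x_1}$. If an edge $e$ has corresponding vectors $(e_1,e_2)$ and $(e_1',e_2')$ in its two triangles, put
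$$c_e(\zeta)=\frac{e_1'+\zeta e_2'}{e_1+\zeta e_2}.$$
Crossing $e$ multiplies $d(x_1+\tau x_2)$ by $c_e(\tau)$, so holonomy maps are affine. A closed leaf is either *hyperbolic*, with return derivative different from $1$, or lies in a maximal annulus of closed leaves, which we again call a *band*.

A *separatrix* is a half-leaf issuing from a vertex. Let $k_j$ be their number at $j\in V$. A half-leaf is *trapped* if it meets the interior of a compact transversal that an orientation-preserving forward holonomy sends into its own interior. Equivalently, it spirals onto or runs along an attracting hyperbolic closed leaf. This is an open condition on the initial point and on $\tau$. Hence
$$G:=\{\tau:\text{ every separatrix of }\mathcal F_\tau\text{ is trapped}\}$$
is open.

**Lemma 2.1.** *Let $\tau\in G$, and suppose all $k_j\ge1$. There are finitely many closed leaves, all hyperbolic. Every half-leaf that does not end at a vertex is closed or trapped.*

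*Proof.* A band is bounded by leaves joining vertices, so there is none. A half-leaf that passes close to a vertex without hitting it follows a separatrix and is trapped. Thus an infinite untrapped half-leaf $L$ stays a fixed distance from $V$.

By Schwartz's theorem [Sc], a minimal set of a $C^2$ flow on a compact surface is a point, a closed orbit or the whole surface. Applied on the orientation double cover, this shows that $L$ accumulates on a closed leaf. That leaf is hyperbolic and $L$ is not trapped, so $L$ equals it.

Finally, orient the closed leaves in the repelling direction. A limit of such leaves is infinite and untrapped, hence closed. Hyperbolic closed leaves are isolated, so they are finite in number. ∎

### 2.2. The doubled aquarium

Glue $\Omega$ along its boundary to its mirror image under $x_1\mapsto-x_1$, and triangulate. This gives a polygonal sphere $S^0$ whose leaves project to the rays. A side with vector $(e_1,e_2)$ has
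$$c_e(\zeta)=\frac{-e_1+\zeta e_2}{e_1+\zeta e_2}.\tag{2.1}$$

Fix one of the finitely many maximal intervals of $\tau>0$ on which no side is characteristic. A corner with $k_j=0$ is a *sink*. Placed at the origin, it lies in one of the sectors $\pm x_1>\tau|x_2|$, $\pm\tau x_2>|x_1|$. Cut off a small *tip* of each sink, by a vertical segment in the first case and a horizontal one in the second. Every ray entering a tip converges to the corner. We take the tips disjoint from a fixed closed disc $B\subset\Omega$.

We replace each doubled tip by a *cap*. In the quadrilateral
$$\{x_1\le0\le x_2,\ 1\le x_2-x_1\le2\},$$
glue the parallel sides by $x\mapsto2x$ and fold the side on the $x_1$-axis at its midpoint. The side on the $x_2$-axis becomes a circle. Glue its two halves to the two copies of the cut, respecting orientation. Every leaf entering the cap is trapped by the closed leaf $x_1+\tau x_2=0$, and no band meets the cap.

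From now on $S$ is the resulting polygonal sphere. It has three properties.

- All $k_j\ge1$.
- Around some vertex the product of the $c_e$ is not identically $\pm1$. If there is a cap, take the endpoint of the folded side, where the product has modulus $2^{\pm1}$. Otherwise take an endpoint of a slanted side, where by (2.1) it is nonconstant.
- If $\tau\in G$ then $\lambda$ is Morse–Smale, by Lemma 2.1. Moreover, $S$ has a band exactly when $\Omega$ does.

## 3. Complex frequencies

### 3.1. Affine spheres

An *affine sphere* is $\hat{\mathbb C}$ with $n\ge3$ marked points $z_j$ and exponents $\beta_j\in\mathbb C$ satisfying $\sum\beta_j=-2$. Its *affine charts* are the local primitives $w$ of constant multiples of $\prod(z-z_j)^{\beta_j}$, with a factor omitted if $z_j=\infty$. This notion is Möbius invariant. Geodesics are curves that are straight in these charts.

For a set $A$ of marked points put
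$$b_A=1+\sum_{j\in A}\beta_j,\qquad b_j=b_{\{j\}},$$
so that $b_{A^c}=-b_A$. Unless $b_j$ is a negative integer, there is a coordinate $y$ centered at $z_j$ in which $y^{b_j}$ is an affine chart, or $\log y$ if $b_j=0$.

If $A\subset\{|z|\le r\}$ and $A^c\subset\{|z|\ge R\}$, then with $\xi=\log z$,
$$\partial_\xi\log\partial_\xi w=b_A+O(r/|z|+|z|/R),\qquad 2r<|z|<R/2.\tag{3.1}$$

A *flat cylinder of modulus $m$* is an affinely embedded copy of $\{0<\operatorname{Re}W<m\}/(W\sim W+i)$ avoiding the marked points. If it separates $A$ from $A^c$ then $b_A=0$, because a simple closed plane curve has turning number one. Conversely, if $b_A=0$, integrating (3.1) shows that the annulus contains a flat cylinder of modulus $\frac1{2\pi}\log(R/r)-C$.

For $2\le|A|\le n-2$ define the *neck length*
$$g_A=g_{A^c}=\min_{i\ne j\in A,\ k\ne l\notin A}\bigl(-\log|\varrho|\bigr),\qquad\varrho=\frac{(z_j-z_i)(z_l-z_k)}{(z_j-z_k)(z_l-z_i)}.$$
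Write $g_A^+=\max(g_A,0)$. Sums over $A$ run over partitions $\{A,A^c\}$.

**Lemma 3.1.**

1. *Normalize a minimizing quadruple by $z_i=0$, $z_l=1$, $z_k=\infty$. Then $A\subset\{|z|\le e^{-g_A}\}$ and $A^c\subset\{|z|\ge1\}$. Conversely, an annulus of modulus $m\ge C$ separating $A$ from $A^c$ contains a round one of modulus $m-C$, and $g_A\ge2\pi m-C$.*
2. *If $0,1,\infty$ are marked, the chordal distances between marked points are at least $\exp(-C(1+\max g_A^+))$.*
3. *Let $(m_{ij})$ be real and symmetric, with zero diagonal and zero row sums. Put $m(A)=\sum_{i,j\in A}m_{ij}$. Then*
$$h:=-\sum_{i\ne j}m_{ij}\log|z_i-z_j|$$
*is Möbius invariant, and $h=\sum_Am(A)g_A^++O(1)$.*

*Proof.* The first assertion of (1) follows by varying $j$ and $l$. The second is Teichmüller's modulus theorem [Ah]. Part (2) follows from (1) and the pigeonhole principle, applied to concentric annuli around one of the two points.

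For (3), take all $z_j$ finite and join two points if their distance is at most $r$. Call the components *clusters*. Let $L_A$ be the $dr/r$-measure of the scales at which $A$ is a cluster. The first scale at which $z_i,z_j$ share a cluster is comparable to $|z_i-z_j|$. Since $m(A)=m(A^c)$, and this vanishes for singletons,
$$h=\sum_Am(A)(L_A+L_{A^c})+O(1).$$
Let $a=\operatorname{diam}A$, $a'=\operatorname{diam}A^c$ and $D=\operatorname{dist}(A,A^c)$. Then $L_A=\log^+(D/a)+O(1)$. The triangle inequality gives
$$\min(1,\max|\varrho|)\asymp\min(1,a/D)\min(1,a'/D),$$
where for the lower bound one takes $|z_i-z_k|=D$. Hence $g_A^+=L_A+L_{A^c}+O(1)$. ∎

The slanted side enters the proof through the next lemma.

**Lemma 3.2.** *Suppose that all $\operatorname{Re}b_j>0$ and some $\operatorname{Im}b_j\neq0$. Then $(m_{ij})$ can be chosen so that $m(A)=1$ whenever $b_A=0$.*

*Proof.* Put $a_j=-\operatorname{Re}\beta_j<1$ and $a_j'=\operatorname{Im}\beta_j$, so that $\sum a_j=2$ and $\sum a_j'=0$. The numbers $a_j'/(1-a_j)$ take both signs, so they are not all equal. We can therefore choose real $q_j$ with $\sum q_j=0$ such that
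$$p_j:=\frac{a_j'q_j+a_j/2}{1-a_j}\quad\text{satisfy}\quad\sum p_j=-1.$$
For $i\ne j$ set $m_{ij}=a_ip_j+a_jp_i+a_i'q_j+a_j'q_i$. For $i=j$ this expression equals $2p_i-a_i$, which is also its sum over all $j$. So the row sums of $(m_{ij})$ vanish.

If $b_A=0$, then $\sum_Aa_j=1$ and $\sum_Aa_j'=0$. Thus $m(A)=2\sum_Ap_j-\sum_A(2p_j-a_j)=1$. ∎

### 3.2. The sphere $S_\zeta$

For $\zeta=\tau+i\epsilon$ with $\epsilon>0$, use $w=x_1+\zeta x_2$ as a chart on each triangle of $S$. The transition maps are complex affine, with linear parts $c_e(\zeta)$. Call the resulting Riemann sphere $S_\zeta$. Its Dirichlet integral is
$$D_\zeta(v)=\int_S\bigl(\epsilon^{-1}|X_\tau v|^2+\epsilon|\partial_{x_1}v|^2\bigr)\,dx.\tag{3.2}$$
The Beltrami coefficient of $S_{\zeta'}$ relative to $S_\zeta$ is
$$\frac{\zeta'-\zeta}{\bar\zeta-\zeta'}\,\frac{d\bar w}{dw}.\tag{3.3}$$
By the Ahlfors–Bers theorem [Ah], cross-ratios of points of $S$ are holomorphic in $\zeta$. So $h$ is harmonic, and each $g_A$ is superharmonic.

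Develop a neighborhood of a vertex $j$ with $j$ at $w=0$. Let $2\pi ib_j(\zeta)$ be the increment of $\log w$ around it. Then $w^{1/b_j}$ is a conformal coordinate at $j$. Hence $S_\zeta$ is the affine sphere with exponents $\beta_j=b_j-1$. At a characteristic corner, $1/b_j$ corresponds to the exponent $\mathfrak l$ of [Li].

The function $e^{2\pi ib_j}$ is rational, and $b_j$ extends holomorphically across every interval without characteristic edges. On such an interval $\operatorname{Re}b_j=k_j/2$. By §2.2, removing finitely many values of $\tau$ leaves open intervals $I_0$ on which:

- no edge is characteristic;
- some $\operatorname{Im}b_j$ has no zero;
- each $b_A$ either has no zero or vanishes identically. In the latter case we call $A$ *flat*.

We fix such a *regular interval* $I_0$. From now on $\tau$ ranges over a compact subinterval, $0<\epsilon\le\epsilon_0$ with $\epsilon_0$ small, and constants may depend on the subinterval.

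The *horizontal* of $S_\zeta$ is the line field given in each triangle by the real $w$-axis. Every edge is within $O(\epsilon)$ of horizontal. Across an edge the horizontal turns by $O(\epsilon)$.

**Lemma 3.3.** *A closed geodesic of $S_\zeta$ crossing $q$ edges has length at least $cq$ in $S$. In an affinely embedded disc $\{|W|<2\}\subset S_\zeta\setminus V$, the horizontal varies by $O(\sqrt\epsilon)$ over $\{|W|\le1\}$.*

*Proof.* Every sufficiently short curve lies in the open star of a vertex. Suppose such a curve develops onto a segment or a circular arc. Its argument seen from the vertex has at most three monotone pieces and total variation at most $2\pi$. A full turn around the vertex takes an angle of at least $\pi/2$. So the curve crosses boundedly many edges.

A segment or circle of length $L$ in $S$ therefore crosses $O(1+L)$ edges. Traversing a closed geodesic many times gives the first claim.

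On each piece of a triangle in the disc write $dW=r\,dw$. The length element of $S$ is $O(|dW|/(\epsilon|r|))$, and its area element is $dA(W)/(\epsilon|r|^2)$. Since $S$ has finite area, Cauchy–Schwarz gives a circle $|W|=\rho\in(1,2)$ of length $O(\epsilon^{-1/2})$. The edges meet the disc in full chords, so $O(\epsilon^{-1/2})$ of these meet $\{|W|\le1\}$. Each turns the horizontal by $O(\epsilon)$. ∎

### 3.3. Necks that are not flat

We allow up to two further marked points, with exponent $0$. Let $d$ be the least distance in $S$ between marked points, and let $M$ be a large constant.

**Lemma 3.4.** *If $A$ is not flat, then $g_A\lesssim\log\frac1\epsilon+\log^+\frac1d$. Without further marked points, $\epsilon|\nabla_\zeta g_A|\lesssim1$ almost everywhere on $\{g_A\ge M\}$.*

*Proof.* Suppose $g=g_A\ge M$, and normalize as in Lemma 3.1(1). By (3.3) and the first variation formula for quasiconformal maps [Ah, Ch. V],
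$$|\partial_\zeta\log\varrho|=\frac1{2\pi\epsilon}\left|\int_{\mathbb C}\frac{\overline{w_z}}{w_z}\,\frac{\varrho-1}{z(z-1)(z-\varrho)}\,dA(z)\right|.$$
Here $w$ is the chart of the triangle containing $z$. The rational kernel differs from $z^{-2}\mathbf 1_{e^{-g}<|z|<1}$ by a function of bounded $L^1$ norm. With $\xi=\log z$ and $\Theta=\overline{w_\xi}/w_\xi$ we obtain
$$\epsilon|\nabla g_A|\lesssim1+\Bigl|\int_{-g<\operatorname{Re}\xi<0}\Theta\,dA(\xi)\Bigr|.$$

The shift $\xi_0=i\pi/(2b_A)$ is bounded. By (3.1), affine charts have bounded distortion on small $\xi$-discs, so Lemma 3.3 applies there. Together these give, a bounded distance away from the two ends,
$$\Theta(\xi+\xi_0)=-\Theta(\xi)+O\bigl(\sqrt\epsilon+e^{\operatorname{Re}\xi}+e^{-g-\operatorname{Re}\xi}\bigr).$$
Integrating yields $\epsilon|\nabla g_A|\lesssim1+\sqrt\epsilon\,g_A$.

At $\epsilon=\epsilon_0$ we have $g_A\lesssim1+\log^+\frac1d$, since quasiconformal maps are bi-Hölder. Gronwall's inequality in $\epsilon$ gives the first claim, and the second follows. ∎

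### 3.4. Flat necks and bands

Let $\gamma$ be a band of $\mathcal F_{\tau_\gamma}$, with $\tau_\gamma\in I_0$. Define its *weight* $\delta_\gamma$ by
$$\delta_\gamma^{-1}=\inf\int_S|\partial_{x_1}v|^2dx.$$
The infimum is over Lipschitz $v$ with $X_{\tau_\gamma}v=0$ that equal $0$ and $1$ on the two sides of $\gamma$. Put
$$p_\gamma(\zeta)=\frac{\delta_\gamma\,\epsilon}{|\zeta-\tau_\gamma|^2}.$$
By (3.2), the modulus of $\gamma$ in $S_\zeta$ is at least $p_\gamma(\zeta)$.

If $\gamma$ separates $A$ from $A^c$, then $\operatorname{Re}b_A(\tau_\gamma)=0$ by the Poincaré–Hopf formula. Also $\operatorname{Im}b_A(\tau_\gamma)=0$, because the return derivative is $1$. So $A$ is flat.

**Lemma 3.5.** *For $M$ large,* $\displaystyle\sum_{\gamma:\ p_\gamma(\zeta)\ge M}p_\gamma(\zeta)\lesssim\sum_{A\text{ flat}}g_A^+(\zeta)$.

*Proof.* By Lemma 3.1(1), it suffices to show that two bands $\gamma,\gamma'$ in the sum with the same partition coincide. Both contain round circles separating $A$ from $A^c$. Such circles are isotopic in $S\setminus V$, since the affine functions on $\mathbb R^3$ separating two finite sets form a convex set. Leaves trace reduced paths in the dual graph. Hence the leaves of $\gamma$ and $\gamma'$ cross the same cyclic sequence of triangles.

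Continue $x_1+\tau_\gamma x_2$ along this sequence to a first integral $F$. On the $j$-th triangle $dF=r_j(dx_1+\tau_\gamma dx_2)$. The function $F$ is periodic because $\gamma$ is a band. Its increment along a leaf of $\gamma'$ is
$$(\tau_\gamma-\tau_{\gamma'})\sum_jr_j\,\Delta_jx_2.$$
The $c_e$ do not change sign on $I_0$, and $S$ is oriented, so the terms $r_j\Delta_jx_2$ all have the same sign. Thus $\tau_\gamma=\tau_{\gamma'}$. All leaves between the two bands then cross the same triangles and are closed, so $\gamma=\gamma'$. ∎

**Lemma 3.6.** *Let $m_0>0$, and let $\epsilon$ be small in terms of $m_0$. If $S_\zeta$ has a flat cylinder of modulus $m\ge m_0$, there is a band $\gamma$ with $|\tau_\gamma-\zeta|\lesssim\sqrt{\epsilon/m}$ and $p_\gamma(\zeta)\gtrsim m$.*

*Proof.* 1. The closed geodesics $\operatorname{Re}W=y$ all cross the same triangles $T_1,\dots,T_q$. On $T_j$ write $dW=r_j\,dw$. Let $il_j(y)$ be the increment of $W$ there, so $\sum l_j=1$. Let $\psi_j$ be the angle between the geodesics and the horizontal. Put $s_j=|\sin\psi_j|$ and $s=\max s_j$. Note that $\psi_j-\psi_k=O(q\epsilon)$ modulo $\pi$.

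The $j$-th segment has length $O((1+s/\epsilon)l_j/|r_j|)$ in $S$. Finiteness of the area gives $\int\sum l_j|r_j|^{-2}dy\lesssim\epsilon$. By Lemma 3.3 and Cauchy–Schwarz,
$$qm\lesssim(1+s/\epsilon)\sqrt{m\epsilon}.$$
With $\theta=\sqrt{\epsilon/m}$ small, this yields
$$q\epsilon\lesssim\theta s,\qquad s_j=s(1+O(\theta)).$$

2. The $j$-th segment is part of a leaf of $\mathcal F_{\tau_j}$, where $\tau_j=\tau-\epsilon\cot\psi_j$. We have
$$|\zeta-\tau_j|=\epsilon/s_j\lesssim\theta/q,\qquad|\tau_j-\tau_k|\lesssim q\epsilon^2/s^2\lesssim\theta\epsilon/s.$$
Take $\tau'\in[\min\tau_j,\max\tau_j]$. Continue $|r_1|(x_1+\tau'x_2)$ along the triangles to a first integral $F$ of $\mathcal F_{\tau'}$, with $dF=r_j'(dx_1+\tau'dx_2)$ on $T_j$. Since $q|\tau'-\zeta|\lesssim\theta$,
$$r_j'/r_j=(|r_1|/r_1)(1+O(\theta)).$$
The increment of $F$ on the $j$-th segment is $(\tau'-\tau_j)l_jB_j$, where
$$B_j=\frac{ir_j'}{r_j(\zeta-\tau_j)}=B_1(1+O(\theta)),\qquad|B_1|\asymp s/\epsilon.$$
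The $B_j$ are real, hence of one sign. So we can choose $\tau'$ for which the total increment along the middle geodesic vanishes. The cylinder encloses a flat set, so the product of the $c_e(\tau')$ around it is $1$. Thus $F$ is single-valued on the cylinder.

3. Along each closed geodesic, $F$ varies by $O(q\epsilon/s)=o(m/s)$. The edges meet the geodesics at angles with sine $s(1+O(\theta))$, so $|dF/dy|=s^{-1}(1+O(\theta))$ along each edge. The level sets of $F$ through the middle third of one edge are therefore closed leaves inside the cylinder. They cover a range of values of length $\asymp m/s$.

The integral of $|\partial_{x_1}F|^2$ over the cylinder is $O(m/\epsilon)$. Truncating and normalizing $F$ shows that the band containing these leaves has $\delta_\gamma\gtrsim m\epsilon/s^2$. Since $|\zeta-\tau'|\asymp\epsilon/s$, we get $p_\gamma(\zeta)\gtrsim m$. ∎

A long flat neck contains a flat cylinder by §3.1. So for flat $A$, with or without further marked points,
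$$g_A\lesssim1+\sup\{p_\gamma(\zeta):|\tau_\gamma-\zeta|\le C\sqrt\epsilon\}.\tag{3.4}$$

## 4. Renormalization

### 4.1. Dilation spheres

The limits of $S_\zeta$ as $\epsilon\to0$ are *dilation spheres*: affine spheres with all $2\operatorname{Re}b_j\in\mathbb Z$, equipped with a parallel line field called horizontal. In charts where it is the real axis, the level lines of $\operatorname{Re}w+\sigma\operatorname{Im}w$ define a foliation $\mathcal F_\sigma$ for each $\sigma\in\mathbb R$.

A marked point is a *cone point* if $\operatorname{Re}b_j>0$ and an *end* if $\operatorname{Re}b_j<0$. A geodesic tending to a cone point is radial in the chart $y^{b_j}$. Separatrices are half-leaves issuing from cone points, and a *saddle connection* is a geodesic joining cone points. If $b_j\ne0$ is imaginary, closed leaves of every $\mathcal F_\sigma$ surround $z_j$ arbitrarily closely, so no leaf tends to it. We call $\sigma$ *trapping* if every separatrix of $\mathcal F_\sigma$ is trapped or tends to an end.

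Replacing the charts $w$ of a dilation sphere $Y$ by $\operatorname{Re}w+\zeta\operatorname{Im}w$ gives a dilation sphere $Y_\zeta$ with the same exponents. Indeed, the change is quasiconformal, so the new charts still have power growth at the punctures. Their exponents are fixed by the monodromy and the index of the horizontal. For both $Y_\zeta$ and $S_\zeta$,
$$\text{the direction }\sigma\text{ at }\zeta=\tau+i\epsilon\text{ is the original direction }\tau+\epsilon\sigma.\tag{4.1}$$

We need to know how leaves cross a neck. Suppose (3.1) holds with $b=b_A$, $\operatorname{Re}b>0$, and with error at most $\eta$. Suppose also that the horizontal turns by at most $\eta$, in affine charts, over unit $\xi$-distance. Parametrize a leaf by $\xi$-arclength $s$, and put $\psi=\arg(b\,d\xi/ds)$. Then
$$\psi(s)+\int^s|b|\sin\psi\quad\text{varies by }O(\eta)\text{ on unit intervals}.\tag{4.2}$$
This also holds in $S_\zeta$ for bounded $\sigma$, since the leaves cross the nearly horizontal edges without reversing.

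Fix $\psi_0>0$ with $|\arg b|+2\psi_0<\pi/2$, and call the leaf *outgoing* when $|\psi|<\psi_0$. Compare (4.2) with the equation $\psi'=-|b|\sin\psi$. For small $\eta$, an outgoing leaf keeps $|\psi|\le2\psi_0$. So $\operatorname{Re}\xi$ increases at a definite rate until the leaf has crossed the annulus.

A separatrix is outgoing near its starting point. A leaf tending to an end, placed at $\infty$, satisfies $\psi'=-|b|\sin\psi+o(1)$. Thus $\psi$ tends to $0$ or $\pi$, and it must be $0$ because $\operatorname{Re}\xi\to\infty$. Such a leaf is eventually outgoing and has infinite developed length.

**Lemma 4.1.** *Suppose that no $b_j$ vanishes and that no saddle connection of $Y$ has direction in an open interval $J$. Then every $\sigma\in J$ is trapping.*

*Proof.* 1. Develop a family of geodesics issuing from a cone point, with directions in $J$, onto the rays $re^{i\vartheta}$, $\vartheta_1<\vartheta<\vartheta_2$. Their maximal lengths $R(\vartheta)\in(0,\infty]$ are lower semicontinuous and bounded below. The region $U=\{0<r<R(\vartheta)\}$ is affinely immersed in $Y$.

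Suppose one of these geodesics accumulates at an unmarked point $x$. It then crosses a transversal through $x$ in the same sense at times $r_k\to R$, at points tending to $x$. Let $a_k$ be the modulus of the derivative of the immersion at these times, in a fixed chart at $x$. Since the geodesic traverses a fixed flow box each time,
$$a_kr_k\ge c,\qquad a_k(R-r_k)\ge c.$$

2. Suppose $R\not\equiv\infty$. Choose $\vartheta$ minimizing $R(\vartheta)/((\vartheta-\vartheta_1)(\vartheta_2-\vartheta))$. Then $U$ contains a truncated cone with vertex $R(\vartheta)e^{i\vartheta}$ and axis along this ray. The geodesic has finite length and is not a saddle connection, so it tends to no marked point. Step 1 applies, and $a_k\to\infty$.

A fixed small transversal at $x$, lifted at time $r_l$, lies in the cone. It flows backwards inside the cone to time $r_k$ and is contracted by $a_k/a_l$. For $l\gg k\gg1$ it is mapped into its own interior. The reversed geodesic is therefore trapped, although it reaches a cone point. This is a contradiction.

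3. So $U$ is an infinite sector. A geodesic that does not tend to an end falls under Step 1. Discs of radius $cr_k$ are immersed, so the Schwarz lemma on the punctured sphere gives $a_kr_k\le C$. A fixed small transversal, lifted at time $r_k$, flows forwards in the sector to time $r_l$ and is contracted by $a_l/a_k\to0$. Hence the geodesic is trapped. ∎

### 4.2. Limits

We use the compactness theorem for marked spheres [MS, Appendix D]. Every sequence of spheres with $n\ge3$ labelled points has a subsequence converging to a finite tree of spheres, in the following sense.

- Each sphere of the tree comes with a Möbius normalization in which the marked points converge to at least three *special points*.
- Each special point is either the limit of a single marked point or a *node*, shared with a neighboring sphere.
- After removing small discs around the special points, the pieces are joined by round annuli without marked points, one for each node.

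If the sequence stays in a compact part of moduli space, there is one sphere. If it leaves every compact part, each sphere has fewer than $n$ special points.

Let $Z_\nu$ be either dilation spheres with fixed exponents, or $S_{\zeta_\nu}$ with $\zeta_\nu\to\tau\in I_0$. Pass to such a subsequence. Give each special point the sum of the limiting exponents of the points converging to it. The affine charts converge locally uniformly away from the special points. The values of $b$ on the two sides of a node are opposite. By Lemma 3.3, along a further subsequence the horizontals converge locally uniformly to parallel line fields. The limit is thus a tree of dilation spheres $Y_1,\dots,Y_N$.

**Lemma 4.2.**

1. *If some $Y_i$ has a flat cylinder, then for large $\nu$ the $Z_\nu$ have flat cylinders with moduli bounded below.*
2. *If $\sigma$ is trapping for every $Y_i$, then all directions in a fixed neighborhood of $\sigma$ are trapping for $Z_\nu$, for large $\nu$.*

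*Proof.* 1. The cylinder encloses a set $A$ whose limiting $b_A$ is zero. Then $b_A=0$ on $Z_\nu$ as well, because the exponents are fixed or $I_0$ is regular. So the monodromy around $A$ is a translation. Since the charts converge, a slightly smaller flat cylinder persists.

2. It suffices to treat an arbitrary sequence $\sigma_\nu\to\sigma$ and a sequence of separatrices, along subsequences. Choose the discs around the special points so small that (4.2) applies in them and in the joining annuli.

Each separatrix starts outgoing and leaves the disc around its cone point. The limit leaf has $|\psi|\le2\psi_0$ all the way back to that point. So it is a separatrix of the corresponding $Y_i$.

If the limit is trapped, so are the approximating leaves, since trapping involves only a compact set of unmarked points. Otherwise it tends to an end, and the approximating leaves enter the disc around that end outgoing. If the end is a marked point, they tend to it. If it is a node, they cross the annulus and emerge from a cone point of the neighboring sphere. We then repeat the argument.

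Spheres are entered through cone points and left through ends, so this path in the tree never backtracks. It therefore terminates. ∎

**Proposition 4.3.** *If a dilation sphere $Y$ has no flat cylinder, its trapping directions form an open dense subset of $\mathbb R$.*

*Proof.* Openness is Lemma 4.2(2) for a constant sequence. For density we use induction on the number of marked points. Let $J$ be an open interval.

1. Suppose $Y_{\zeta_\nu}$ leaves every compact part of moduli space for some $\zeta_\nu$ converging to a point of $J$. The limit spheres have fewer marked points. They have no flat cylinders, by Lemma 4.2(1). By induction they have a common trapping direction. Lemma 4.2(2) and (4.1) give a trapping direction of $Y$ in $J$.

2. Otherwise, as always happens when $n=3$, the $Y_\zeta$ stay in a compact part of moduli space as $\zeta$ approaches a compact subinterval of $J$. The cross-ratios are then bounded holomorphic functions. By Fatou's theorem they have nontangential limits at some $\tau\in J$. Let $Y'$ be a subsequential limit of $Y_{\tau+i/\nu}$.

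We have $(Y_{\tau+i/\nu})_\zeta=Y_{\tau+\zeta/\nu}$. Normalized quasiconformal maps converge when their Beltrami coefficients converge almost everywhere with a uniform bound below $1$. Hence the marked points of $Y'_\zeta$ do not depend on $\zeta$.

An affine sphere is determined by its marked points and exponents. So the normalized quasiconformal map $Y'\to Y'_\zeta$ is a self-map $\Phi$ of $Y'$, isotopic to the identity relative to the marked points. Its corresponding lift to the universal cover satisfies
$$w\circ\Phi=\alpha(\operatorname{Re}w+\zeta\operatorname{Im}w)+\alpha'$$
for some constants $\alpha,\alpha'$. The lift fixes every cusp. The developed positions of all cone points are therefore fixed by the real affine map on the right. For $\zeta\ne i$ this map is not the identity, so these positions are collinear.

Thus all saddle connections of $Y'$ are parallel. No $b_j$ vanishes, since $Y$ has no flat cylinder. Lemma 4.1 gives a trapping direction of $Y'$, and we conclude as in Step 1. ∎

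**Proposition 4.4.** *For a compact interval $I\subset I_0$ there is $c>0$ such that, for $\tau\in I$ and $0<\epsilon<c$, one of the following holds:*

- (a) *$G\cap(\tau-\epsilon,\tau+\epsilon)$ contains an interval of length $c\epsilon$;*
- (b) *some band satisfies $p_\gamma(\tau+i\epsilon)\ge c$ and $|\tau_\gamma-\tau|\le\sqrt\epsilon/c$.*

*Proof.* Otherwise take counterexamples $\zeta_\nu$ with $c=1/\nu$, and a limit tree of $S_{\zeta_\nu}$. If a limit sphere has a flat cylinder, Lemmas 4.2(1) and 3.6 give (b) with a fixed constant. If none does, Proposition 4.3 gives a common trapping direction in $(-1,1)$. Lemma 4.2(2) then gives (a) with a fixed constant. Either case is a contradiction. ∎

## 5. The entropy estimate

**Proposition 5.1.** *Let $I\subset I_0$ be a compact interval, $E=(I\setminus G)\cup\partial I$, and $d(\tau)=\operatorname{dist}(\tau,E)$. Then*
$$\int_I\log^+\frac1{d(\tau)}\,d\tau<\infty,\qquad\sum_{\tau_\gamma\in I}\delta_\gamma<\infty.$$

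*Proof.* For small $\eta>0$ put
$$T_\eta=1+\int_{\sqrt\eta}^1\bigl|\{\tau\in I:d(\tau)<\epsilon\}\bigr|\,\frac{d\epsilon}\epsilon,\qquad\Sigma_\eta=\sum_{\tau_\gamma\in I,\ \delta_\gamma\ge5M\eta}\delta_\gamma.$$
We prove
$$T_\eta\lesssim1+\Sigma_\eta,\qquad\Sigma_\eta\lesssim\sqrt{T_\eta}.\tag{5.1}$$
Since $T_\eta$ is finite, these bound both quantities uniformly. Letting $\eta\to0$ then finishes the proof.

1. Apply Proposition 4.4 at the points with $d(\tau)<\epsilon$. Points within $\sqrt\epsilon/c$ of $\partial I$ contribute $O(1)$ to $T_\eta$, and we discard them.

In case (a), the middle third of the interval lies in $\{c\epsilon/3\le d\le2\epsilon\}$. By Fubini, the points in case (a) have measure $O(|I\cap\{c\epsilon/3\le d\le2\epsilon\}|)$. This has a bounded integral against $d\epsilon/\epsilon$.

In case (b), we have $\tau_\gamma\in I$, $\epsilon\le\delta_\gamma/c$ and $|\tau-\tau_\gamma|\le\sqrt{\delta_\gamma\epsilon/c}$. So each band contributes $O(\delta_\gamma)$. Only bands with $\delta_\gamma\ge c\sqrt\eta\ge5M\eta$ occur. This proves the first inequality in (5.1).

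2. Choose $(m_{ij})$ by Lemma 3.2, using the exponents at one point of $I_0$. Let $h$ be the resulting harmonic function. Put
$$H=\sum_{A\text{ flat}}g_A^+,\qquad Q=\sum_{A\text{ not flat}}\bigl((g_A-M)^+\bigr)^2.$$
Lemma 3.1(3) gives
$$H\le h+C+C\sqrt Q.\tag{5.2}$$
Lemma 3.4 and the superharmonicity of $g_A$ give
$$Q\lesssim\log^2\tfrac1\epsilon,\qquad\Delta Q\le C\epsilon^{-2}.\tag{5.3}$$

Both $Q$ and $h$ are integrable up to the real axis near $I$. For $h$, note that $h\ge-C\log\frac1\epsilon$ by (5.2). Fix a small $\rho$. The mean value property bounds the integral of $|h|$ over every circle $|\zeta-\tau-i\rho|=r<\rho$. Now integrate in $\tau$ and let $r\to\rho$.

3. Let $\varphi_0$ equal $0$ on $E$, equal $(\tau-a)^2(b-\tau)^2/(b-a)^2$ on each bounded gap $(a,b)$ of $E$, and equal $d^2$ outside $I$. Then $\varphi_0\asymp d^2$, and $\varphi_0'$ is Lipschitz.

Fix a cutoff $\chi(\zeta)\ge0$, equal to $1$ near $I$ and supported close to $I$. Put $\varphi=\eta+c_1\varphi_0$, with $c_1\le1$ so small that $\chi=1$ on the graph of $\varphi$ near $I$. The function $\Psi=\chi\cdot(\epsilon-\varphi(\tau))^+$ has compact support in the upper half plane. Its Laplacian is
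$$\Delta\Psi=\omega+O(1),\qquad\omega:=\chi\,(1+\varphi'^2)\,d\tau\ \text{ on the graph }\epsilon=\varphi(\tau),$$
where $O(1)$ is a function bounded uniformly in $\eta$. Green's formula and Step 2 give
$$\int h\,d\omega=O(1),\qquad\int Q\,d\omega\le C+C\iint\Psi\,\epsilon^{-2}\,d\tau\,d\epsilon\lesssim T_\eta.$$
By (5.2) and Cauchy–Schwarz, $\int H\,d\omega\lesssim\sqrt{T_\eta}$.

4. If $\tau_\gamma\in I$, then $\tau_\gamma\in E$ by Lemma 2.1. For $|\tau-\tau_\gamma|\le\eta$ we thus have $\eta\le\varphi\le2\eta$, and $p_\gamma\ge\delta_\gamma/(5\eta)$ on the graph. Lemma 3.5 now gives $\Sigma_\eta\lesssim\int H\,d\omega$. This proves the second inequality in (5.1). ∎

*Proof of Theorem 3.* Let $\Lambda$ correspond to the finitely many values of $\tau$ removed in §2.2 and §3.2. Let $\mathcal G$ correspond to $G$ in the regular intervals. The map $\lambda\mapsto\tau$ is a diffeomorphism, so §2.2 and Proposition 5.1 give the theorem. ∎

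## 6. The spectral measure

### 6.1. Reduction to the sphere

An element of $H^1(S^0)$ is a pair $v^\pm\in H^1(\Omega)$ with equal traces. On it $X_\tau v=\bigl((\partial_{x_2}\mp\tau\partial_{x_1})v^\pm\bigr)$. We first check that the caps do not affect Dirichlet integrals.

**Lemma 6.1.** *Every $v\in H^1(S^0)$ agrees outside the tips with some $\tilde v\in H^1(S)$ satisfying $D_\zeta(\tilde v)\lesssim D_\zeta(v)$, and conversely. Let $K$ be a compact subset of a slightly enlarged doubled tip, avoiding the corner. Then $\inf_{a\in\mathbb C}\int_K|v-a|\,dx\lesssim D_\zeta(v)^{1/2}$.*

*Proof.* Develop the doubled tip with the corner at $w=0$, and use the coordinate $\log w$. Traverse the cut in one copy and return in the other. By the choice of cut, $\log|w|$ is monotone along this loop with speed $\asymp1$, while $\arg w$ has speed $O(\epsilon)$.

The loop therefore lifts to a periodic Lipschitz graph, and the tip lifts to one side of it. So the tip is uniformly bi-Lipschitz to a half-infinite cylinder. The coordinate $\log w$ turns the cap, cut along its fold, into a cylinder of circumference $\log2$ and height close to $\pi$.

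The first claim follows from the trace and extension theorems for $H^{1/2}$ of the circle modulo constants. We take the extensions to be constant outside a collar. Loops homothetic to the cut lift to translates of the same graph. The trace inequality on these loops gives the second claim. ∎

Define
$$N(\zeta)=\sup\Bigl\{\inf_{a\in\mathbb C}\Bigl(\int_S|v-a|\,dx\Bigr)^2:D_\zeta(v)\le1\Bigr\}.$$

**Lemma 6.2.** *For $f\in C_c^\infty(\Omega)$, we have $\mu_f([\lambda^2-\epsilon,\lambda^2+\epsilon])\le C_f\,\epsilon\,(1+N(\tau+i\epsilon))$.*

*Proof.* Conjugate $P$ to $\tilde P=\Delta_\Omega^{-1}\partial_{x_2}^2$ on $H_0^1(\Omega)$. The left side is the supremum of $|\int fu|^2$ over unit vectors $u$ in the corresponding spectral subspace of $\tilde P$. Such $u$ satisfy $\|(\partial_{x_2}^2-\tau^2\partial_{x_1}^2)u\|_{H^{-1}}\lesssim\epsilon$.

The vector field $\bigl(\frac1{2\tau}\partial_{x_2}u,\frac\tau2\partial_{x_1}u\bigr)$ therefore has curl $O(\epsilon)$ in $H^{-1}$. Since $\Omega$ is simply connected, it equals $\nabla q+O_{L^2}(\epsilon)$ for some $q\in H^1(\Omega)$.

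Put $v^\pm=q\pm u/2$. Direct substitution gives $\|X_\tau v\|_{L^2}\lesssim\epsilon$, so $D_\zeta(v)\lesssim\epsilon$. For every constant $a$ we have $u=(v^+-a)-(v^--a)$. Now apply Lemma 6.1 and the definition of $N$, comparing the constants on the overlaps next to the cuts. ∎

### 6.2. Upper bounds

**Lemma 6.3.** *Let $I'\subset I_0$ be a compact interval containing $I$ in its interior. For $\tau\in I$ and small $\epsilon$,*
$$N(\zeta)\lesssim\log\frac1\epsilon+\sum_{\tau_\gamma\in I'}p_\gamma(\zeta).\tag{6.1}$$
*If $\tau\in G$, then $N(\tau+i\epsilon)$ stays bounded as $\epsilon\to0$.*

*Proof.* 1. Uniformize $S_\zeta$ with three vertices at $0,1,\infty$, and let $d_\zeta$ be the chordal distance. Estimating with the Green function of the round sphere gives
$$N(\zeta)\lesssim\iint_{S\times S}\Bigl(1+\log^+\frac1{d_\zeta(x,x')}\Bigr)dx\,dx'.$$
Add $x,x'$ to the marked points. By Lemma 3.1(2), Lemma 3.4 and (3.4), the integrand is bounded by the right side of (6.1) plus $C\log^+\frac1d$. Here $d$ is the least distance between points of $V\cup\{x,x'\}$. This last term is integrable in $(x,x')$, which proves (6.1).

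2. Let $\tau\in G$ and $D_\zeta(v)\le1$, so that $\|X_\tau v\|_{L^2}\le\sqrt\epsilon$. Take a transversal to a closed leaf $L$ on which the return map is $y\mapsto\rho y$, with $\rho<1$. Let $a_L$ be the mean of $v$ over $|y|<\epsilon$. Let $\mathfrak m(r)$ be the mean of $|v-a_L|$ over $|y|<r$.

A flow box of width $\epsilon$ and fixed length has bounded shape in $S_\zeta$. So the trace inequality gives $\mathfrak m(\epsilon)\lesssim1$. Integrating $X_\tau v$ once around $L$ gives
$$\mathfrak m(r)\le\mathfrak m(\rho r)+C\sqrt{\epsilon/r}.$$
Summing the geometric series, we get $\int_{U_L}|v-a_L|\lesssim1$ on a fixed neighborhood $U_L$ of $L$.

3. By Lemma 2.1, $S\setminus V$ is covered by finitely many open sets, each of which moves along the leaves into some $U_L$ in bounded time. Near a vertex one moves along the separatrices. On each of these sets $\int|v-a_L|\lesssim1$. The constants $a_L$ belonging to overlapping sets differ by $O(1)$. Since $S\setminus V$ is connected, $N\lesssim1$. ∎

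### 6.3. Lower bounds

**Lemma 6.4.** *Let $\tau\in G\cap I_0$. There is an infinite-dimensional space of bounded functions $u_0$ on the disc $B$ such that, for all $f\in C_c^\infty(B^\circ)$,*
$$\Bigl|\int fu_0\Bigr|^2\le C_{u_0}\liminf_{\epsilon\to0}\int\frac{\epsilon\,d\mu_f(z)}{(z-\lambda^2)^2+\epsilon^2}.$$

*Proof.* 1. By Lemma 2.1, some leaf through the first copy of $B^\circ$ is not closed and is trapped in both directions. The leaves through a short transversal at such a point form an embedded strip. Its width decays geometrically at both ends.

Extend a smooth, compactly supported function on the transversal to a function $v_0$ that is constant on leaves and zero off the strip. At each end, cut it off over unit length, where the width is $\asymp\epsilon$. The resulting $v_\epsilon$ satisfies
$$\|X_\tau v_\epsilon\|_{L^2}^2\lesssim\epsilon,\qquad\|\nabla v_\epsilon\|^2_{L^2}\lesssim\epsilon^{-1}.$$
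Thus $D_\zeta(v_\epsilon)\lesssim1$, and $v_\epsilon\to v_0$ in $L^1$.

2. Transfer $v_\epsilon$ to $S^0$ by Lemma 6.1, and put $u_\epsilon=v_\epsilon^+-v_\epsilon^-\in H^1_0(\Omega)$. Factoring $\partial_{x_2}^2-\tau^2\partial_{x_1}^2$ and using (3.2), we find $\|(\tilde P-\lambda^2-i\epsilon)u_\epsilon\|^2\lesssim\epsilon$. Cauchy–Schwarz gives the inequality, with $u_0=(v_0^+-v_0^-)|_B$.

If $u_0=0$, then on $B^\circ$ the function $v_0^+$ is annihilated by both $\partial_{x_2}\pm\tau\partial_{x_1}$. It is then constant, so the profile on the transversal is zero. Hence the $u_0$ form an infinite-dimensional space. ∎

### 6.4. Proof of Theorem 1

1. Let $f\in C_c^\infty(\Omega)$, and regard $\mu_f$ as a measure in the variable $\tau$. By Lemmas 6.2 and 6.3, its upper derivative is finite at every point of $G\cap I_0$. By de la Vallée Poussin's theorem, it is absolutely continuous there.

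Let $E$ be as in Proposition 5.1. Let $K\subset E$ be a compact set containing no $\tau_\gamma$, and let $K_\epsilon$ be its $\epsilon$-neighborhood. The same lemmas give
$$\mu_f(K)\lesssim\frac1\epsilon\int_{K_\epsilon}\mu_f([\tau-\epsilon,\tau+\epsilon])\,d\tau\lesssim|K_\epsilon|\log\frac1\epsilon+\sum_{\tau_\gamma\in I'}\delta_\gamma\int_{K_\epsilon}\frac{\epsilon\,d\tau}{(\tau-\tau_\gamma)^2+\epsilon^2}.$$
The first term is at most $\int_{\{d<\epsilon\}}\log\frac1d$, which tends to $0$ by Proposition 5.1. Each integral in the second term is at most $\pi$ and tends to $0$. Since $\sum\delta_\gamma<\infty$, the second term also tends to $0$. Thus $\mu_f(K)=0$.

The singular part of $\mu_f$ is therefore carried by the countable set of band frequencies, together with a finite set independent of $f$. Since $C_c^\infty(\Omega)$ is dense in $H^{-1}(\Omega)$, this proves (1) and the "only if" part of (3).

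2. Given a band, let $v$ be a Lipschitz function, constant on leaves and compactly supported in the band. Then $u=v^+-v^-\in H_0^1(\Omega)$ satisfies $\tilde Pu=\lambda^2u$. As in Lemma 6.4, $u=0$ only if $v=0$. This completes (3).

3. Write the absolutely continuous subspace as a direct integral $\int_{[0,1]}^\oplus\mathcal H_z\,dz$, and let $\hat f(z)\in\mathcal H_z$ be the component of $f$. Choose real $f_k\in C_c^\infty(B^\circ)$ with dense span in $L^1(B)$. By Fatou's theorem, for almost every $z$ the Poisson integral of $\mu_f$ tends to $\pi\|\hat f(z)\|^2$, for all $f$ in this span.

By Theorem 3, Lemma 6.4 applies at almost every $z=\lambda^2$. It gives infinitely many independent functionals on the span that vanish on the kernel of $f\mapsto\hat f(z)$. So the $\hat f_k(z)$ span an infinite-dimensional space for almost every $z\in[0,1]$. This proves (2). ∎

## 7. Evolution problem

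*Proof of Theorem 2.* 1. Duhamel's formula gives
$$\mathcal E(t)=\int\Bigl|\int_0^te^{-is\sqrt z}\cos\lambda s\,ds\Bigr|^2d\mu_f(z).\tag{7.1}$$
The inner integral is $\frac12\int_0^te^{is(\lambda-\sqrt z)}ds+O(1)$. By Lebesgue's theorem for the Fejér kernel,
$$\mathcal E(t)/t\to\pi\lambda\|\hat f(\lambda^2)\|^2\quad\text{for almost every }\lambda.$$

Given $f_0$, take $f=f_0+\sum_ka_kf_k$, with $f_k$ as in §6.4. Let the $a_k$ be independent and uniformly distributed in sufficiently rapidly shrinking intervals around $0$. For almost every $z$ some $\hat f_k(z)$ is nonzero, so $\hat f(z)\ne0$ with probability one. By Fubini, almost surely $\hat f(z)\ne0$ for almost every $z$. The perturbation can be made arbitrarily small, which proves (1).

2. A closed ray in a band separates the corners on $S^0$ into two sets. Both are nonempty, by the Poincaré–Hopf formula. Multiplying the monodromies around the corners in one set, we find that its return derivative is $\prod_e|c_e(\tau)|^{n_e}$. The product is over the sides, and the $n_e\in\{0,\pm1\}$ are not all zero.

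Under the hypothesis of (2), the zeros and poles of the functions (2.1) are all distinct. So each of these finitely many products equals $1$ for only finitely many $\tau$. There are thus finitely many band frequencies. By Theorem 1(3), there are finitely many eigenvalues.

Away from these frequencies and from $\Lambda$, Lemmas 6.2 and 6.3 give
$$\mu_f([\lambda^2-\epsilon,\lambda^2+\epsilon])\lesssim\epsilon\log\tfrac1\epsilon$$
locally uniformly in $\lambda$. The integrand in (7.1) is $O(\min(t^2,|z-\lambda^2|^{-2}))$. Summing over dyadic distances from $\lambda^2$ gives $\mathcal E(t)=O(t\log t)$. ∎
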